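\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz-cd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
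\newcommand{\cC}{\mathscr{C}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\orb}{/\!\!/}
\DeclareMathOperator{\Flow}{Flow}
\DeclareMathOperator{\Cell}{Cell}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\colim}{colim}

\title{The moduli space of framed flow categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parindent0em
\parskip0.4em

\begin{abstract}
We determine the homotopy type of the space of framed flow categories, in which moduli spaces vary in families and cancelling pairs of objects are born and die. It is the homotopy pullback of the space of finite spectra and $QS^0$ over Waldhausen's $A(*)$, and the corresponding statement holds over any base space. So the flow categories with a given stable homotopy type form a copy of the stable smooth $h$-cobordism space. The stable homotopy type classifies families with at most one parameter but not families with two, and some three-parameter families of spectra come from no family of flow categories.
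\end{abstract}

\maketitle

\section{Introduction}

Cohen, Jones and Segal \cite{CJS} organized the flow lines of a Morse function or Floer functional into a \emph{framed flow category}, and showed how to build a spectrum from one. Their construction underlies the Khovanov stable homotopy type of Lipshitz and Sarkar \cite{LS}. Abouzaid and Blumberg \cite{AB} have since proved that framed flow categories, with bimodules as morphisms, are a model for spectra.

Being related by a bimodule is a looser condition than being related by a deformation. Building on \cite{JLS,LOS1}, Lobb, Orson and Sch\"utz \cite{LOS2} developed a calculus of moves for flow categories which imitates the bifurcations along a path of Morse functions. They conjectured that flow categories with the same stable homotopy type are related by these moves, and proved this in homological width at most three. Their conjecture belongs to a larger problem, that of deciding what a flow category knows beyond its spectrum. Morse theory suggests looking for the answer in families with many parameters.

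\begin{question}\label{q:main}
Does every family of finite spectra come from a family of framed flow categories? If it does, is that family unique up to deformation?
\end{question}

We answer this for any number of parameters. We also allow the flow categories to lie over a space $B$, meaning that objects are labelled by points of $B$ and flow lines by paths. They form a space $\cF(B)$ (Definition \ref{def:moduli}). The Cohen--Jones--Segal construction $\X$ takes values in the stable $\infty$-category $\Sp^f(B)$ of finite parametrized spectra over $B$. The algebraic $K$-theory of this category is Waldhausen's $A(B)$ \cite{Wal85}, and there is a unit map from $Q(B_+)=\Omega^\infty\Sigma^\infty B_+$ to $A(B)$. Our main result is the following, in which the superscript $\simeq$ denotes the space of objects and equivalences.

\begin{theorem}\label{thm:main}
For every space $B$ of the homotopy type of a CW complex there is a homotopy cartesian square
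\[
\begin{tikzcd}
\cF(B)\arrow[r,"\chi"]\arrow[d,"\X"'] & Q(B_+)\arrow[d]\\
\Sp^f(B)^\simeq\arrow[r] & A(B),
\end{tikzcd}
\]
where $\chi$ sends a flow category to the signed count of its objects.
\end{theorem}

Thus a family of flow categories amounts to a family of spectra together with a lift of its $A$-theory Euler characteristic to stable homotopy. The cofibre of the unit map is the smooth Whitehead spectrum, so the stable parametrized $h$-cobordism theorem \cite{WJR} gives the next statement.

\begin{corollary}\label{cor:hcob}
If $B$ is a compact smooth manifold, every homotopy fibre of $\X\colon\cF(B)\to\Sp^f(B)^\simeq$ is homotopy equivalent to the stable space of smooth $h$-cobordisms on $B$.
\end{corollary}

For ordinary framed flow categories, where $B$ is a point, we can say exactly where the answer to Question \ref{q:main} turns from yes to no.

\begin{corollary}\label{cor:point}
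Let $B$ be a point.
\begin{enumerate}
\item The fundamental groupoid of $\cF(*)$ is equivalent to the groupoid of finite spectra and homotopy classes of equivalences. Every family of finite spectra over a $2$-complex comes from a family of framed flow categories. Over a $1$-complex this family is unique up to deformation.
\item Up to deformation there are exactly two families of acyclic framed flow categories over $S^2$. There are infinitely many over $S^{4k}$ for each $k\geq1$.
\item There is a family of sphere spectra over $S^3$ which comes from no family of framed flow categories.
\end{enumerate}
\end{corollary}

To prove Theorem \ref{thm:main} we first use a Pontryagin--Thom construction to trade families of flow categories for families of cell structures. We then compute the space of cell structures on an object of an arbitrary stable $\infty$-category (Theorem \ref{thm:cells}). The main step is to show, by sliding and cancelling cells, that this space is a torsor under the space of cell structures on the zero object.

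The closest earlier work concerns cell complexes and chain complexes. In an unpublished manuscript \cite{IW}, Igusa and Waldhausen describe the fibre of $Q(B_+)\to A(B)$ by families of acyclic cell complexes and elementary expansions. The analogue for chain complexes over a discrete ring is the Whitehead category of Igusa and Klein \cite{IK,Igusa}, which goes back to Volodin's $K$-theory and to Hatcher--Wagoner \cite{HW}. We take from these sources the use of partial orders and of split cancelling pairs, and the acyclic case of Theorem \ref{thm:cells} has the same form as their results. Our argument does not depend on them. It treats all objects, not only acyclic ones, and this is what gives the obstruction to existence. The filtration in Lemma \ref{lem:rank} is in the spirit of Rognes' rank filtration \cite{Rognes}. Section \ref{sec:collapse} follows the idea of \cite{CJS}; a comparison of filtered flow categories with diagrams of spectra, in the setting of bimodules, is given by Hedenlund and Oldervoll \cite{HO}. We know of no earlier determination of the space of flow categories.

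There are three things we do not prove. First, on path components Corollary \ref{cor:point}(1) is the counterpart of the conjecture of \cite{LOS2} with paths in place of moves, and we do not factor a path into the particular moves listed there. Second, the equivalence in Corollary \ref{cor:hcob} passes through $A$-theory, and we do not show that it is induced by fibrewise Morse functions. Third, we do no analysis, so we make no assertion that a given Floer problem produces a family in our sense.

\subsection{A rough idea of the moduli space}
In a family over a simplex $\Delta^n$, the moduli space $\M(x,y)$ is a framed manifold with corners of dimension $|x|-|y|-1+n$ mapping to $\Delta^n$. Its boundary consists of the part over $\partial\Delta^n$ and of the broken flow lines
\[
\bigcup_z\M(x,z)\times_{\Delta^n}\M(z,y).
\]
Take $n=1$. When $|x|>|y|$, the space $\M(x,y)$ is a framed cobordism, as in the extended Whitney trick of \cite{LOS1}. When $|x|=|y|$ it is a finite set, and its points are handle slides. With more parameters there can be flow lines which raise the grading. We therefore order the objects, as the action does in Floer theory, and let flow lines go down in the order.

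The space $\cF(B)$ is glued together from these families. The gluing allows us to change the order, and to add or remove an isolated pair of objects joined by a single flow line. Objects carry no automorphisms, just as the critical points of Igusa's framed functions have trivialized unstable directions.

\subsection{Plan of attack}
Section \ref{sec:families} defines $\cF(B)$. Section \ref{sec:cells} introduces cell structures, states Theorem \ref{thm:cells}, and identifies the corner $Q(B_+)$ of the square. Section \ref{sec:calculus} contains the calculus of cell structures which completes the proof of that theorem. These two sections involve no manifolds. In Section \ref{sec:collapse} we compare flow categories with cell structures. Section \ref{sec:proof} assembles the main theorem, and Section \ref{sec:examples} derives the corollaries and gives examples.

\section{Families of framed flow categories}\label{sec:families}

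We work with compactly generated spaces. We write $V^+$ for a one-point compactification, and $\Omega(b,b')$ for the space of Moore paths in $B$ from $b$ to $b'$. Colimits, fibres and pullbacks of homotopy types are homotopy colimits, fibres and pullbacks.

\subsection{Framed families}
An \emph{object poset} is a finite partially ordered set $P$ with a function $|\cdot|\colon P\to\Z$, called the grading. The order and the grading need not be related. A \emph{refinement} $P\to P'$ is a bijection which preserves the grading and the order; its inverse need not preserve the order.

As in \cite{CJS,LS}, we record framings by embedding the moduli spaces in cornered Euclidean spaces. We make one change of convention to accommodate handle slides: there is a corner coordinate for each intermediate object, not for each intermediate grading.

Fix $N$ larger than the absolute values of the gradings. Give $\R^{2N}$ the coordinates $u_i$ with $-N<i\leq N$, and put
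\[
H=[0,\infty)\times\R^{2N},\qquad L=\R\times\R^{2N}.
\]
The first coordinate of $H$ is called $t$, and $(1,0)$ is the \emph{centre} of $H$. Let $\ell\colon H^+\to L^+$ be the map $(t,u)\mapsto(\log t,u)$, which collapses the boundary. Write $L=L'\times L''$, where $L'$ is spanned by the coordinates $u_i$ with $i\leq0$ and $L''$ by the others. Each object $z$ has its own copies $H_z$ and $L_z=L_z'\times L_z''$. We split $\partial H_z=O_z\times I_z$, where $O_z$ has the coordinates $u_i$ with $i\leq|z|$ and $I_z$ has those with $i>|z|$. For $x>y$ define
\[
\E(x,y)=O_x\times\prod_{y<z<x}H_z\times I_y,\qquad
\LL(x,y)=L'_x\times\prod_{y<z<x}L_z\times L''_y .
\]
Then $\dim\E(x,y)-\dim\LL(x,y)=|x|-|y|-1$. For $y<z<x$, let $\partial_z\E(x,y)$ be the face $t_z=0$. We have
\begin{equation}\label{eq:faces}
\begin{split}
\partial_z\E(x,y)&=\E(x,z)\times\E(z,y)\times\textstyle\prod_wH_w,\\
\LL(x,y)&=\LL(x,z)\times\LL(z,y)\times\textstyle\prod_wL_w,
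\end{split}
\end{equation}
where $w$ runs over the objects between $y$ and $x$ which are incomparable with $z$.

A smooth map from a manifold with corners to a vector space is \emph{regular} if $0$ is a regular value of its restriction to every open stratum. A subset is a \emph{neat submanifold} if it is locally the zero set of a regular map.

\begin{definition}\label{def:family}
A \emph{$\Delta^n$-family of framed flow categories over $B$}, with objects $P$, consists of continuous maps $b_x\colon\Delta^n\to B$ for $x\in P$, and of the following data for each $x>y$.
\begin{enumerate}
\item A compact neat submanifold $\M(x,y)\subset\Delta^n\times\E(x,y)$.
\item A framing of its normal bundle, that is, a smooth, fibrewise surjective bundle map $\varphi_{xy}\colon T(\Delta^n\times\E(x,y))|_{\M(x,y)}\to\LL(x,y)$ with kernel $T\M(x,y)$.
\item A continuous map $\gamma_{xy}$ which assigns a path in $\Omega(b_x(p),b_y(p))$ to each point of $\M(x,y)$ lying over $p\in\Delta^n$.
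\end{enumerate}
For $y<z<x$ we require that
\[
\M(x,y)\cap\big(\Delta^n\times\partial_z\E(x,y)\big)=\big(\M(x,z)\times_{\Delta^n}\M(z,y)\big)\times\{\text{centres}\}
\]
under \eqref{eq:faces}. On this face, $\varphi_{xy}$ must restrict to $(\varphi_{xz},\varphi_{zy},d\ell)$, and $\gamma_{xy}$ must be the concatenation of $\gamma_{xz}$ and $\gamma_{zy}$.
\end{definition}

Neatness forces the fibre products to be transverse. For $n=0$ we have a framed flow category, whose composition maps are the inclusions of the faces.

A simplicial operator maps each open face of a simplex submersively onto an open face. So families can be pulled back, and they form a simplicial set $\Flow_N(P)$. There are three further operations.

\emph{Stabilization} replaces $N$ by $N+1$. The moduli spaces are placed at zero in the new coordinates, and the framings are extended by the identity. We write $\Flow(P)$ for the union over $N$.

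\emph{Refinement} along $P\to P'$ places $\M(x,y)$ at the centre of each new factor $H_z$ and extends the framing by $d\ell$. Newly comparable pairs receive empty moduli spaces. This makes $\Flow$ a functor on the category of object posets and refinements.

\emph{Disjoint union} is the evident isomorphism $\Flow(P)\times\Flow(P')\cong\Flow(P\sqcup P')$.

\subsection{Births, deaths and the moduli space}
Let $k\in\Z$ and $b\colon\Delta^n\to B$. The \emph{trivial pair} of type $(b,k)$ has two objects $z^-<z^+$, of gradings $k$ and $k+1$, both labelled by $b$. Its moduli space is $\Delta^n\times\{0\}$, with constant paths. Its framing is the isomorphism $\E(z^+,z^-)\cong\LL(z^+,z^-)$ which matches the $2N+1$ coordinates in the order in which they are written. This is compatible with stabilization.

\begin{definition}\label{def:moduli}
Let $\mathbf F_n$ be the category whose objects are the $\Delta^n$-families of framed flow categories over $B$, with arbitrary object poset. A morphism $\cC\to\cC'$ is an injection of object sets which exhibits $\cC'$ as a refinement of the disjoint union of $\cC$ with finitely many trivial pairs. The \emph{moduli space} $\cF(B)$ is the classifying space of the simplicial category $\mathbf F_\bullet$.

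A \emph{family} over a CW complex $\Lambda$ is a map $\Lambda\to\cF(B)$, and a \emph{deformation} is a homotopy of such maps.
\end{definition}

By a \emph{monoid} we shall always mean an $E_\infty$-monoid in spaces. We use the following standard facts. Finite products of monoids are also coproducts, and geometric realizations of monoids are computed on underlying spaces. The cofibre of a homomorphism $M\to D$ is the homotopy orbit space $D\orb M$. Group-like monoids are the same as connective spectra, and the group completion of the free monoid on a space $Y$ is $Q(Y_+)$; see \cite{Segal}.

Let $\cT$ be the free monoid on $B\times\Z$. Disjoint union makes $\colim_P\Flow(P)$ a monoid, where the colimit is over object posets and refinements. Trivial pairs define a homomorphism to it from $\cT$.

\begin{lemma}\label{lem:orbits}
There is an equivalence $\cF(B)\simeq\big(\colim_P\Flow(P)\big)\orb\cT$.
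\end{lemma}

\begin{proof}
Let $\mathbf D_n\subset\mathbf F_n$ consist of the refinements, and let $\mathbf T_n$ be the groupoid of disjoint unions of trivial pairs. Their classifying spaces realize to $\colim_P\Flow(P)$ and $\cT$. A morphism of $\mathbf F_n$ is an isomorphism class of pairs consisting of $\mathscr T\in\mathbf T_n$ and a morphism $\cC\sqcup\mathscr T\to\cC'$ of $\mathbf D_n$. Such pairs have no automorphisms. So $\mathbf F_n$ is the category $\langle\mathbf T_n,\mathbf D_n\rangle$ of \cite{Grayson}, which is the Grothendieck construction of the action, and its classifying space is the homotopy orbit space. Now realize in $n$.
\end{proof}

\section{Cell structures}\label{sec:cells}

In this section and the next, $\bC$ is a small stable $\infty$-category with a map $B\to\bC^\simeq$, written $b\mapsto\Sph_b$. We put $\Sph^k_b=\Sigma^k\Sph_b$, and assume that every object of $\bC$ is a finite iterated extension of such objects. The case we need is $\bC=\Sp^f(B)$, with $\Sph_b$ the parametrized spectrum $\Sigma^\infty\Omega(-,b)_+$.

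\subsection{Filtered objects}
A \emph{downset} of a poset is a subset closed under passing to smaller elements.

\begin{definition}
Let $P$ be a finite poset. A \emph{$P$-filtered object} is a functor $(S,T)\mapsto X(T/S)$ from the poset of pairs of downsets $S\subset T$ to $\bC$, with three properties.
\begin{enumerate}
\item $X(S/S)=0$.
\item $X(T/S)\to X(U/S)\to X(U/T)$ is a cofibre sequence for $S\subset T\subset U$.
\item $X(S/(S\cap T))\to X((S\cup T)/T)$ is an equivalence for all $S,T$.
\end{enumerate}
We write $X(T)=X(T/\emptyset)$, and call $X(P)$ the \emph{total object}. The space of $P$-filtered objects is $\Fil(P)$.
\end{definition}

For $x\in P$ let $\gr_xX=X(T/(T\setminus x))$, where $T$ is any downset in which $x$ is maximal. Such $T$ form a poset with a least element, so by (3) the choice is immaterial.

A filtered object is the same thing as the diagram $x\mapsto X(P_{\leq x})$ on $P$, and $X(T)$ is the colimit of this diagram over $T$. So if $x$ is maximal in $P$, then a $P$-filtered object is the same as a $(P\setminus x)$-filtered object $X$, an object $\gr_x$, and an \emph{attaching map}
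\begin{equation}\label{eq:attach}
\Sigma^{-1}\gr_x\longrightarrow X(P_{<x}).
\end{equation}

An order-preserving map $f\colon P\to R$ pulls back downsets, and so gives a pushforward $f_*\colon\Fil(P)\to\Fil(R)$. Downsets $S\subset T$ give a subquotient map $\Fil(P)\to\Fil(T\setminus S)$. Both operations are restrictions along maps of lattices of downsets, so they compose coherently. For $P=\{1<\dots<n\}$, the space $\Fil(P)$ is Waldhausen's $S_n\bC^\simeq$, and these operations give its simplicial structure. By definition, $K(\bC)=\Omega|S_\bullet\bC^\simeq|$.

\subsection{The space of cell structures}
\begin{definition}
For an object poset $P$, let $\Cell(P)$ be the space of $P$-filtered objects $X$ together with points $b_x\in B$ and equivalences $\gr_xX\simeq\Sph^{|x|}_{b_x}$. That is,
\[
\Cell(P)=\Fil(P)\times_{(\bC^\simeq)^P}B^P .
\]
\end{definition}

This is a functor under refinements, and $\Cell(P\sqcup P')\simeq\Cell(P)\times\Cell(P')$.

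We also fix a choice of \emph{trivial pairs}. By this we mean, for each $k$, a map $e_k\colon B\to\Cell(\{z^-<z^+\})$, with $|z^-|=k$ and $|z^+|=k+1$, which lifts the diagonal $B\to B\times B$ and has total object zero. One example is the filtration $\Sph_b^k\to0$.

For a finite poset $R$, define
\[
\cD_R=\colim_{(P,h)}\Cell(P).
\]
The colimit is over object posets $P$ with an order-preserving map $h\colon P\to R$, and over refinements commuting with $h$. This is a monoid under disjoint union. Pushforward along $h$ is a homomorphism $\cD_R\to\Fil(R)$, where the target is a monoid under direct sum.

Placing trivial pairs in the fibres of $h$ gives a homomorphism $\cT^R\to\cD_R$. Its composite to $\Fil(R)$ lands in the contractible space of zero objects. We therefore get a homomorphism
\[
\cE_R:=\cD_R\orb\cT^R\longrightarrow\Fil(R).
\]
When $R=\{1<\dots<n\}$ we write $\cD_n$ and $\cE_n$, and we put $\cE=\cE_1$. Pushforwards and subquotients make $\cD_\bullet$ and $\cE_\bullet$ simplicial monoids over $S_\bullet\bC^\simeq$, with $\cD_0$ and $\cE_0$ points. Inner faces merge two fibres of $h$, and outer faces discard one. By construction, $\cE_\bullet$ is the levelwise cofibre of a map $\cT^\bullet\to\cD_\bullet$ from the bar construction of $\cT$.

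\begin{theorem}\label{thm:cells}
There is a cartesian square
\[
\begin{tikzcd}
\cE\arrow[r]\arrow[d] & Q(B_+)\arrow[d]\\
\bC^\simeq\arrow[r] & K(\bC).
\end{tikzcd}
\]
The left-hand map takes the total object, and the right-hand map is the infinite loop map extending $b\mapsto[\Sph_b]$.
\end{theorem}

The square will come from the map of simplicial monoids $\cE_\bullet\to S_\bullet\bC^\simeq$. We identify its upper right corner now, and show that it is cartesian in the next section.

\subsection{Forgetting the attaching maps}
Let $\cA_\bullet$ be defined as $\cD_\bullet$ is, but using only discrete posets $P$. For these, $\Cell(P)=B^P$. So $\cA_\bullet$ is the bar construction of the free monoid on $B\times\Z$. There is a map $\cA_\bullet\to\cD_\bullet$, and it has a retraction which remembers only $h$, the gradings and the labels $b_x$.

\begin{lemma}\label{lem:rank}
The map $|\cA_\bullet|\to|\cD_\bullet|$ is an equivalence.
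\end{lemma}

\begin{proof}
Simplicial operators do not increase the number of elements of $P$, so both spaces are filtered by this number. For a non-empty object poset $P$, let $J(P)$ be the following pointed simplicial set. Its $n$-simplices, apart from the basepoint, are the order-preserving maps $P\to\{1<\dots<n\}$. A face is the basepoint if it would discard an element of $P$. The functor $J$ is contravariant under refinements.

For $k\geq1$, the $k$th filtration quotient of $|\cD_\bullet|$ is the homotopy coend of $|J(P)|\wedge\Cell(P)_+$ over the object posets with $k$ elements. The quotient for $|\cA_\bullet|$ is the same coend, with $J$ replaced by the subfunctor which equals $J$ on discrete posets and is a point on all others. Here we use that only a discrete poset can be refined to a discrete poset.

The space $|J(P)|$ is the one-point compactification of the set of order-preserving maps $P\to(0,1)$. This set is homeomorphic to the closed convex cone of order-preserving maps $P\to\R$. If $P$ is not discrete, the cone is not a linear subspace. It is then homeomorphic to a closed half-space, and $|J(P)|$ is contractible.

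So the map is an equivalence on filtration quotients, and hence on homology. Both spaces are connected monoids, hence simple, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:Q}
The single cells of grading zero induce an equivalence $Q(B_+)\to\Omega|\cE_\bullet|$. The composite to $K(\bC)$ is the infinite loop map extending $b\mapsto[\Sph_b]$.
\end{proposition}

\begin{proof}
The connected monoid $|\cE_\bullet|$ is the cofibre of $|\cT^\bullet|\to|\cD_\bullet|$. By Lemma \ref{lem:rank} the retraction $|\cD_\bullet|\to|\cA_\bullet|$ is an equivalence. It sends the trivial pair of type $(b,k)$ to the sum of $(b,k)$ and $(b,k+1)$. After looping, the map is therefore the self-map $1+\tau$ of the spectrum $\bigvee_{k\in\Z}\Sigma^\infty B_+$, where $\tau$ shifts $k$ by one.

For any abelian group $G$, multiplication by $1+\tau$ on $G[\tau^{\pm1}]$ is injective, and the summand in degree zero maps isomorphically to the cokernel. So the summand $k=0$ maps by an equivalence to the cofibre. The last assertion holds because the total object of the single cell $(b,0)$ is $\Sph_b$.
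\end{proof}

\section{A calculus of cell structures}\label{sec:calculus}

For $X\in\bC$, let $\cE(X)$ be the fibre of $\cE\to\bC^\simeq$ over $X$. It is non-empty by our assumption on $\bC$. The monoid $\cG=\cE(0)$ acts on each $\cE(X)$ by disjoint union. Our aim is to show that $\cG$ is group-like and that each $\cE(X)$ is a torsor under it.

\subsection{Assembling cell structures}

\begin{lemma}\label{lem:assembly}
Let $X$ be an $R$-filtered object. Passing to the subquotients $h^{-1}(r)$ gives an equivalence from the fibre of $\cE_R\to\Fil(R)$ over $X$ to $\prod_{r\in R}\cE(\gr_rX)$.
\end{lemma}

\begin{proof}
Call $(P,h)$ \emph{lexicographic} if $h(x)<h(y)$ implies $x<y$. Adding these relations to an arbitrary $(P,h)$ defines a left adjoint to the inclusion of the lexicographic pairs. So those pairs are cofinal. They form the product over $r\in R$ of copies of the category of object posets, by $P\mapsto(P_r)_r$ with $P_r=h^{-1}(r)$. For lexicographic $P$ we claim that
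\begin{equation}\label{eq:lex}
\Fil(P)\longrightarrow\Fil(R)\times_{(\bC^\simeq)^R}\prod_r\Fil(P_r)
\end{equation}
is an equivalence.

We use induction on the total number of elements of $P$ and $R$. Let $r$ be maximal in $R$. If $P_r$ is empty, removing $r$ changes neither side. Otherwise take a maximal $x\in P_r$, and compare the two sides over the corresponding spaces for $P\setminus x$. Fix a $(P\setminus x)$-filtered object $Y$ and an object $\gr_x$. There is a cofibre sequence
\[
Y(h^{-1}R_{<r})\longrightarrow Y(P_{<x})\longrightarrow Y',
\]
where $Y'$ is the subquotient on $(P_r)_{<x}$. By \eqref{eq:attach}, the remaining datum on the left of \eqref{eq:lex} is a map $\Sigma^{-1}\gr_x\to Y(P_{<x})$. On the right it is a map $\alpha\colon\Sigma^{-1}\gr_x\to Y'$, together with an extension over the new cell of the connecting map to $\Sigma Y(h^{-1}R_{<r})$. Such an extension is a null-homotopy of the composite of $\alpha$ with the connecting map. By the cofibre sequence these data agree, which proves the claim.

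Adding labels to \eqref{eq:lex} and taking the colimit proves the lemma with $\cD$ in place of $\cE$. The monoid $\cT^R$ acts trivially on $\Fil(R)$, so its orbits can be taken fibrewise. It acts on the product of the fibres one factor at a time, and the lemma follows.
\end{proof}

Forgetting $h$ now gives an \emph{assembly map}
\[
\mu_X\colon\prod_{r\in R}\cE(\gr_rX)\longrightarrow\cE(X(R)).
\]
It has two properties.
\begin{enumerate}
\item[(A1)] If $R$ is discrete, then $\mu_X$ is disjoint union.
\item[(A2)] Let $f\colon R\to R'$ preserve the order. Then $\mu_X$ is homotopic to the map which first assembles the subquotients on the sets $f^{-1}(r')$, and then applies $\mu_{f_*X}$.
\end{enumerate}
The first holds because $P$ is then the disjoint union of the $P_r$. The second holds because $\cE_R\to\cE$ factors through $\cE_{R'}$, compatibly with subquotients.

Taking $f$ bijective in (A2), we see that assembly is unchanged when the order on $R$ is refined. This is how we shall slide cells past one another.

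For a cofibre sequence $X'\to X\to X''$, write $c'*c''\in\cE(X)$ for the assembly of $c'\in\cE(X')$ and $c''\in\cE(X'')$. The product $*$ is associative by (A2). If $X'$ or $X''$ is zero, the filtration is a refinement of a discrete one, so that
\begin{equation}\label{eq:acyclic}
c*g\simeq c\sqcup g\simeq g*c\qquad(c\in\cE(X),\ g\in\cG).
\end{equation}
Here and below, $\simeq$ between two formulas means a homotopy between the maps they define. We write $\Sigma X$ for the cofibre of $X\to0$.

\begin{lemma}\label{lem:slide}
Let $X\to Y\to Z$ be a cofibre sequence, and use its pushout square to identify the cofibre of $Y\to Z$ with $\Sigma X$. For $c\in\cE(X)$, $d\in\cE(Z)$ and $a\in\cE(\Sigma X)$ we have
\[
(c*d)*a\simeq(c*a)\sqcup d\quad\text{in }\cE(Z),
\]
where $c*a\in\cG$ is formed using $X\to0\to\Sigma X$.
\end{lemma}

\begin{proof}
Let $R=\{1,2,3\}$ with the relations $1<2$ and $1<3$. The pushout square is an $R$-filtered object, whose values on the downsets $\{1\}$, $\{1,2\}$, $\{1,3\}$ and $R$ are $X$, $Y$, $0$ and $Z$. Its graded pieces are $X$, $Z$ and $\Sigma X$. Refining to $1<2<3$ shows that the assembly of $(c,d,a)$ is $(c*d)*a$. Refining to $1<3<2$ shows that it is $(c*a)*d$. Now apply \eqref{eq:acyclic}.
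\end{proof}

\subsection{Cancelling cell structures}

\begin{lemma}\label{lem:cancel}
For every $c\in\cE(X)$ there is an $a\in\cE(\Sigma X)$ such that $c*a$ lies in the identity component of $\cG$. In particular $\cG$ is group-like.
\end{lemma}

\begin{proof}
We may assume that $c$ comes from $\Cell(P)$ with $P$ totally ordered, and we use induction on the number of cells. With no cells there is nothing to prove. With one cell, $c$ is an equivalence $X\simeq\Sph^k_b$. The trivial pair $e_k(b)$ then has the form $c*a$, and it lies in the identity component by the definition of $\cE$.

Otherwise $c=c_1*c_2$ for a cofibre sequence $X_1\to X\to X_2$, where each $c_i$ has fewer cells. Choose $a_i\in\cE(\Sigma X_i)$ by induction. The filtration $X\to X_2\to0$ has graded pieces $X$, $\Sigma X_1$ and $\Sigma X_2$. By Lemma \ref{lem:slide},
\[
c*a_1=(c_1*c_2)*a_1\simeq(c_1*a_1)\sqcup c_2\simeq c_2 .
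\]
Hence $c*(a_1*a_2)\simeq c_2*a_2$, and we take $a=a_1*a_2$.

When $X=0$ we have $c*a\simeq c\sqcup a$, so every element of $\pi_0\cG$ has an inverse.
\end{proof}

\begin{proposition}\label{prop:torsor}
For every $c\in\cE(X)$, the map $\lambda_c\colon\cG\to\cE(X)$ given by $g\mapsto c\sqcup g$ is an equivalence.
\end{proposition}

\begin{proof}
For $a\in\cE(\Sigma X)$ define $\rho_a\colon\cE(X)\to\cG$ by $d\mapsto d*a$. Applying Lemma \ref{lem:slide} to $X\to X\to0$ gives
\[
\rho_a\lambda_c(g)\simeq(c*g)*a\simeq(c*a)\sqcup g .
\]
As $\cG$ is group-like, $\rho_a\lambda_c$ is an equivalence. So $\lambda_c$ has a left homotopy inverse.

Now let $R=\{1,2,3\}$ with the relations $1<3$ and $2<3$. Consider the $R$-filtered object with value $X$ on $\{1\}$ and on $\{2\}$, value $X\oplus X$ on $\{1,2\}$, and total object $X$, where $X\oplus X\to X$ is the fold map. Choose $a\in\cE(\gr_3)$. Dividing out $\{1\}$ or $\{2\}$ gives two identifications of $\gr_3$ with $\Sigma X$. Let $a'$ and $a''$ be the resulting images of $a$. We assemble $(c,d,a)$ for variable $d\in\cE(X)$. Refining to $1<2<3$ and to $2<1<3$ gives
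\[
c*(d*a')\simeq d*(c*a'') .
\]
Both brackets lie in $\cG$. By \eqref{eq:acyclic} the left side is $\lambda_c\rho_{a'}(d)$, and the right side is $d\sqcup(c*a'')$. The right side is an equivalence in $d$, since $\cG$ is group-like. So $\lambda_c$ also has a right homotopy inverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cells}]
The homomorphism $\cG\to\cE_1$ extends to a map $\cG^\bullet\to\cE_\bullet$ from the bar construction, which places the $i$th factor in $h^{-1}(i)$. Its composite to $S_\bullet\bC^\simeq$ lands in the zero objects. By Lemma \ref{lem:assembly} and Proposition \ref{prop:torsor}, every fibre of $\cE_n\to S_n\bC^\simeq$ is a torsor under $\cG^n$. Therefore $\cE_n\orb\cG^n\simeq S_n\bC^\simeq$ for every $n$.

Realizing gives a cofibre sequence of connected monoids
\[
|\cG^\bullet|\longrightarrow|\cE_\bullet|\longrightarrow|S_\bullet\bC^\simeq| .
\]
It is a cofibre sequence of connective spectra, and hence a fibre sequence. Since $\cG$ is group-like, $\Omega|\cG^\bullet|\simeq\cG$. So the fibres of $\Omega|\cE_\bullet|\to K(\bC)$, when non-empty, are torsors under $\cG$.

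The canonical map $\cE_1\to\Omega|\cE_\bullet|$ is $\cG$-equivariant and covers $\bC^\simeq\to K(\bC)$. On each fibre it is a map of $\cG$-torsors, and so an equivalence. Thus the square is cartesian, and Proposition \ref{prop:Q} identifies its right-hand side.
\end{proof}

\section{Collapse maps}\label{sec:collapse}

From now on $\bC=\Sp^f(B)$. We compare $\Flow(P)$ with $\Cell(P)$ through a space of Pontryagin--Thom collapse maps.

\begin{definition}
A point of $\Coll_N(P)$ consists of points $b_x\in B$ for $x\in P$, and of pointed maps
\[
\kappa_{xy}\colon\E(x,y)^+\longrightarrow\LL(x,y)^+\wedge\Omega(b_x,b_y)_+\qquad(x>y).
\]
On each face $\partial_z\E(x,y)$ we require $\kappa_{xy}=\kappa_{xz}\wedge\kappa_{zy}\wedge\ell$. Here we use \eqref{eq:faces}, concatenate the paths, and apply $\ell$ to each factor $H_w$.
\end{definition}

Stabilization smashes $\kappa_{xy}$ with the identity of the new coordinates. Refinement smashes it with $\ell$ on the new factors, and assigns constant maps to newly comparable pairs. We write $\Coll(P)$ for the colimit over $N$. Again $\Coll(P\sqcup P')=\Coll(P)\times\Coll(P')$.

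Choose a total order extending that of $P$. List the pairs $x>y$ by increasing $x$, and for fixed $x$ by decreasing $y$. Then the boundary values of $\kappa_{xy}$ are prescribed by earlier maps. The prescriptions on $\partial_z$ and $\partial_w$ agree where these faces meet: both are a triple product if $z$ and $w$ are comparable, and both are constant if not.

The targets of $\kappa_{xy}$ form a fibration with section over $B\times B$, and $(\E(x,y)^+,\partial\E(x,y)^+)$ is a CW pair. So adjoining the $\kappa_{xy}$ one at a time presents $\Coll_N(P)\to B^P$ as a tower of Serre fibrations. We call it \emph{the tower}.

\subsection{From collapse maps to manifolds}
In a singular simplex of $\Coll_N(P)$, each $\kappa_{xy}$ has an $\LL(x,y)$-component, which is defined on an open subset of $\Delta^n\times\E(x,y)$ and has compact zero set. Let $\Coll^{\pitchfork}_N(P)\subset\Sing\Coll_N(P)$ consist of the simplices for which all these components are smooth and regular near their zero sets. Taking the zero sets, with the derivatives as framings and with the given paths, defines a map to $\Flow_N(P)$.

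\begin{proposition}\label{prop:PT}
Both maps in
\[
\Flow_N(P)\longleftarrow\Coll^{\pitchfork}_N(P)\longrightarrow\Sing\Coll_N(P)
\]
are weak equivalences. They commute with stabilization, refinement and disjoint union.
\end{proposition}

\begin{proof}
The last sentence is clear from the definitions.

We show that the left-hand map is a trivial Kan fibration. Suppose given a $\Delta^n$-family, and collapse maps for it over $\partial\Delta^n$. We construct the $\kappa_{xy}$ in the order of the tower. At each step $\kappa_{xy}$ is prescribed on the boundary of $\Delta^n\times\E(x,y)$. By Definition \ref{def:family}, it has the correct zero set, derivative and paths there.

First we find a smooth map to $\LL(x,y)$, on a neighbourhood of $\M(x,y)$, which vanishes on $\M(x,y)$, has derivative $\varphi_{xy}$ along it, and has the prescribed boundary values. These conditions are convex, so by a partition of unity it is enough to meet them locally. By neatness there are local coordinates in which $\M(x,y)$ is the zero set of some Euclidean coordinates, and the faces are coordinate hyperplanes for the others. Start with any map satisfying the first two conditions. Its error on each face vanishes to second order along $\M(x,y)$. The inclusion--exclusion formula for the coordinate projections extends the errors to a smooth map with the same property, and we subtract this map.

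On a small closed tubular neighbourhood $U$, the resulting map vanishes only on $\M(x,y)$. The set $U$ deformation retracts to the union of $\M(x,y)$ with the part of $U$ in the boundary. The path component is given on this union, so it extends over $U$ by the path fibration. Outside $U$ we need a map to $(\LL(x,y)^+\setminus0)\wedge\Omega(b_x,b_y)_+$ with given boundary values. This target is contractible, so the extension exists.

For the right-hand map, it is enough to show that a singular simplex whose boundary lies in $\Coll_N^\pitchfork(P)$ can be homotoped into $\Coll_N^\pitchfork(P)$ relative to its boundary. A deformation retraction is then built by induction over the simplices. We modify the $\kappa_{xy}$ in the order of the tower, extending each homotopy to the later maps by the lifting property. At the step $(x,y)$ we arrange, near the relevant zero sets, that
\begin{itemize}
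\item[$(*)$] $\kappa_{xy}$ is smooth and regular, and for every $w<y$ the product $\kappa_{xy}\wedge\kappa_{yw}$ is regular on $\Delta^n\times\E(x,y)\times\E(y,w)$.
\end{itemize}

Condition $(*)$ already holds on the boundary of $\Delta^n\times\E(x,y)$. Over $\partial\Delta^n$, the product is, up to factors $\ell$, the restriction of the regular map $\kappa_{xw}$ to a face. On $\partial_z\E(x,y)$ the two maps in question are, up to factors $\ell$,
\[
\kappa_{xz}\wedge\kappa_{zy}\qquad\text{and}\qquad\kappa_{xz}\wedge\kappa_{zy}\wedge\kappa_{yw}.
\]
The second is the restriction of $\kappa_{xz}\wedge\kappa_{zw}$ to a face, so both are regular by $(*)$ for $(x,z)$.

Approximate the $\LL(x,y)$-component of $\kappa_{xy}$, relative to the boundary, by a map which is smooth near its zero set. By compactness $(*)$ then holds near the boundary. Now add $\beta v$, where $v\in\LL(x,y)$ is small and $\beta$ is a cut-off function which vanishes near the boundary and is positive near the remaining zeros. The maps $\kappa_{yw}$ are regular already. So where $\beta>0$, the maps in $(*)$ are regular as functions of the point and $v$ together. By Sard's theorem, $(*)$ holds for almost every small $v$.
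\end{proof}

\subsection{From collapse maps to cell structures}

\begin{construction}\label{con:CJS}
This is the Cohen--Jones--Segal construction in our conventions. Let $\kappa\in\Coll_N(P)$. For $x\in P$ put
\[
W(x)=O_x\times L''_x\times\prod_{z<x}H_z\times\prod_{z\not\leq x}L_z .
\]
The boundary of $W(x)$ is the union of the faces $t_y=0$ for $y<x$. Such a face contains $\E(x,y)$ as a factor. Apply $\kappa_{xy}$ to that factor, apply $\ell$ to the factors $H_w$ with $w$ incomparable to $y$, and leave the other factors alone. Since $L_x=L_x'\times L_x''$, the result is a map from the compactified face to $W(y)^+\wedge\Omega(b_x,b_y)_+$.

For $b\in B$, use these maps and concatenation of paths to glue together the spaces
\[
W(x)^+\wedge\Omega(b,b_x)_+\qquad(x\in P).
\]
The face conditions on $\kappa$ say that the gluings agree on corners. Call the result $Y(b)$. It is a module over the path category of $B$, and the cells with $x$ in a downset $S$ form a submodule $Y_S$.

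Let $V=\prod_{z\in P}L_z$, and define a $P$-filtered parametrized spectrum by $X(T/S)=\Sigma^{-V}\Sigma^\infty(Y_T/Y_S)$. The map $\ell$ identifies the interior of $W(x)$ with $O_x\times L_x''\times\prod_{z\neq x}L_z$. Cancelling common coordinates gives
\[
\gr_xX\simeq\Sigma^{O_x-L'_x}\Sph_{b_x}=\Sph^{|x|}_{b_x}.
\]

The same formulas apply over a singular simplex of $\Coll_N(P)$, and the inclusions of its faces induce equivalences on all graded pieces. So we obtain a map $\Coll_N(P)\to\Cell(P)$.

Refinement does not change $Y$, because the new faces of $W(x)$ are sent to the basepoint. Stabilization suspends $Y$ by exactly the coordinates added to $V$. So does passing from $P$ to $P\sqcup P'$, on the summand belonging to $P$. These identifications are compatible with one another and with the identifications of the graded pieces. We therefore have a symmetric monoidal natural transformation $\Coll\to\Cell$.
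\end{construction}

\begin{proposition}\label{prop:CJS}
The map $\Coll(P)\to\Cell(P)$ is an equivalence.
\end{proposition}

\begin{proof}
We use induction on the size of $P$. Let $x$ be maximal, and compare the fibres over
\[
\Coll(P\setminus x)\times B\simeq\Cell(P\setminus x)\times B.
\]
If $P_{<x}$ is empty, both fibres are points, so suppose it is not. Then $W(x)^+$ is a disc and $\partial W(x)^+$ is a sphere.

By the tower, the first fibre is the space of compatible systems $(\kappa_{xy})_{y<x}$. For a downset $S\subset P_{<x}$, let $F(S)$ be the subspace on which $\kappa_{xy}$ is constant for all $y\notin S$, in the colimit over $N$. Let $F'(S)$ be the space of stable maps $\partial W(x)^+\to Y_S(b_x)$. Gluing with the constant path at $b_x$ gives a map
\[
\theta_S\colon F(S)\longrightarrow F'(S).
\]
By \eqref{eq:attach} and the Yoneda lemma, the second fibre is $F'(P_{<x})$, and the map of fibres is $\theta_{P_{<x}}$.

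Raising $|x|$ by one multiplies $O_x$ by $\R$, and changes nothing else in these definitions. This replaces $F(S)$, $F'(S)$ and $\theta_S$ by their loops. So, as $|x|$ varies, $\theta_S$ is a map of $\Omega$-spectra. We show by induction on $S$ that it is an equivalence. The case $S=\emptyset$ is trivial.

Let $y$ be maximal in $S$. At a point of $F(S)$ the map $\kappa_{xy}$ is constant on the boundary of $\E(x,y)$. By the tower we get a fibre sequence
\[
F(S\setminus y)\longrightarrow F(S)\longrightarrow\colim_N\Map_*\big(\E(x,y)^+/\partial,\ \LL(x,y)^+\wedge\Omega(b_x,b_y)_+\big).
\]
It maps to the fibre sequence of stable mapping spaces induced by $Y_{S\setminus y}\to Y_S\to Y_S/Y_{S\setminus y}$.

On the bases, the map smashes $\kappa_{xy}$ with an identity, and then precomposes with the collapse of $\partial W(x)^+$ onto its open face $t_y=0$. That collapse is a homotopy equivalence of spheres. The dimension of $\LL(x,y)$ tends to infinity with $N$, while $\dim\E(x,y)-\dim\LL(x,y)$ is fixed. So the map of bases is an equivalence by the Freudenthal suspension theorem. The five lemma, applied to the homotopy groups of the spectra, completes the induction.
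\end{proof}

\section{Proof of main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:PT} and \ref{prop:CJS} give a chain of symmetric monoidal natural equivalences between $\Flow(P)$ and $\Cell(P)$. Taking colimits gives an equivalence of monoids
\[
\colim_P\Flow(P)\simeq\cD_1 .
\]

A trivial pair lifts to $\Coll^\pitchfork$, naturally in $b\colon\Delta^n\to B$. Its collapse map is the linear isomorphism used to frame it, together with the constant path. The resulting cell structure has both labels equal to $b$. Its attaching map is an equivalence, so its total object is zero. We use these cell structures as the trivial pairs $e_k$ of Section \ref{sec:cells}. The equivalence above is then one of monoids under $\cT$, and Lemma \ref{lem:orbits} gives
\[
\cF(B)\simeq\cD_1\orb\cT=\cE .
\]
Under this equivalence the total object is $\X$, as given by Construction \ref{con:CJS}.

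Now apply Theorem \ref{thm:cells}. We have $K(\Sp^f(B))=A(B)$, because the $K$-theory of finite retractive spaces over $B$ is unchanged by stabilization \cite[\S1.6, \S2.1]{Wal85}. The infinite loop map extending $b\mapsto[\Sph_b]$ is the unit map. Finally, the proof of Proposition \ref{prop:Q} shows that $\chi$ sends a flow category to the class of $\sum_x(-1)^{|x|}b_x$.
\end{proof}

\section{Obstructions and examples}\label{sec:examples}

Let $\Wh(B)$ be the infinite loop space of the cofibre of the unit map, which is the smooth Whitehead spectrum of $B$. Theorem \ref{thm:main} says that
\begin{equation}\label{eq:fibre}
\cF(B)\xrightarrow{\ \X\ }\Sp^f(B)^\simeq\longrightarrow\Wh(B)
\end{equation}
is a fibre sequence. The fibres of $\X$ are non-empty, and so they are all equivalent to $\Omega\Wh(B)$. We can now give the general answer to Question \ref{q:main}.

\begin{corollary}\label{cor:obstruction}
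A family of finite spectra $\Lambda\to\Sp^f(B)^\simeq$ comes from a family of framed flow categories over $B$ if and only if its class in $[\Lambda,\Wh(B)]$ vanishes. In that case the deformation classes of such families, each equipped with an identification of its spectra with the given ones, form a torsor under $[\Lambda,\Omega\Wh(B)]$.
\end{corollary}

\begin{proof}
By \eqref{eq:fibre}, a lift to $\cF(B)$ is the same as a null-homotopy of the composite to $\Wh(B)$.
\end{proof}

This condition has the same shape as the one found by Dwyer, Weiss and Williams \cite{DWW} for a fibration to come from a bundle of compact smooth manifolds.

\begin{proof}[Proof of Corollary \ref{cor:hcob}]
By \cite[Theorem 0.1]{WJR}, for a compact smooth manifold $B$ the stable space of smooth $h$-cobordisms on $B$ is homotopy equivalent to $\Omega\Wh(B)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:point}]
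We use three known results.
\begin{itemize}
\item $\pi_i\Wh(*)=0$ for $i\leq2$. By \cite{WJR}, this follows from the $h$-cobordism theorem and Cerf's theorem \cite{Cerf}.
\item $\pi_3\Wh(*)\cong\Z/2$, and the generator of $\pi_3B\mathrm{Aut}(\Sph)\cong\pi_2^{st}$ has non-zero image in it \cite{BW}.
\item $\pi_{4k+1}\Wh(*)\otimes\Q\cong\Q$ for $k\geq1$. This follows from the rational equivalence $A(*)\to K(\Z)$ \cite{Wal78} and Borel's calculation \cite{Borel}.
\end{itemize}
By the first, the fibres of $\X$ are simply connected. So $\X$ is an equivalence on fundamental groupoids, and the rest of (1) is obstruction theory.

The zero spectrum has a contractible space of automorphisms. So the acyclic flow categories form a component of $\cF(*)$ which is equivalent to $\Omega\Wh(*)$. This component is simply connected, its second homotopy group is $\Z/2$, and its homotopy group in degree $4k$ is infinite. This gives (2).

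For (3), take the family $S^3\to B\mathrm{Aut}(\Sph)\subset\Sp^f(*)^\simeq$ classified by $\eta^2\in\pi_2^{st}$. Its class in $\pi_3\Wh(*)$ is non-zero, so Corollary \ref{cor:obstruction} applies.
\end{proof}

Over a base which is not simply connected, the stable homotopy type can fail to classify even single flow categories.

\begin{example}
For connected $B$ the group $\pi_1\Wh(B)$ is the Whitehead group of $\pi_1B$ \cite{WJR}. So the acyclic framed flow categories over $B$ are classified up to deformation by this group.

Suppose that $\pi_1B$ is cyclic of order $5$, with generator $g$. Let $\cC$ have two objects $x>y$, with $|x|=|y|+1$, both at the basepoint. Let $\M(x,y)$ consist of two positively framed points labelled by the loops $g$ and $g^{-1}$, and one negatively framed point labelled by the constant loop. Up to sign the attaching map is $u=g+g^{-1}-1$. This is a unit, with inverse $g^2+g^{-2}-1$, so $\X(\cC)=0$.

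As a cell structure, $\cC$ is obtained from a trivial pair by changing the identification of the upper cell by $u^{\pm1}$, up to sign. By \eqref{eq:fibre}, an automorphism of an object acts on the components of its space of cell structures by translation through its class in $\pi_1\Wh(B)$. The class of $u$ has infinite order in the Whitehead group \cite{Milnor}. So $\cC$ cannot be deformed to the empty flow category, and its iterated disjoint unions are pairwise inequivalent.
\end{example}

\begin{remark}
Theorem \ref{thm:cells} applies equally to the finite modules over any ring spectrum. It describes the fibre of the unit map from $QS^0$ to their $K$-theory as a space of acyclic triangular complexes. To deduce the analogue of Theorem \ref{thm:main} for oriented or complex-oriented flow categories, one would need only the corresponding version of Section \ref{sec:collapse}. We have not carried this out.
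\end{remark}

\end{document}
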